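\documentclass{amsart}
\usepackage{amssymb, hyperref}

\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{restatemain}{Theorem \ref{mainthm}}
\newtheorem*{restatesquare}{Corollary \ref{cor:square}}
\newtheorem*{restatelarge}{Theorem \ref{thm:large}}

\title[A counterexample to Kahn's conjecture]{List-coloring line graphs and squares: a counterexample to Kahn's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kahn conjectured that for hypergraphs with edges of bounded size, the fractional chromatic index, the chromatic index and the list-chromatic index are asymptotically equal. He proved this for edges of size two. We show that both equalities fail for edges of size three: for an absolute $\varepsilon>0$ and arbitrarily large $\Delta$, there are $3$-uniform multihypergraphs with $\chi'=\Delta$ and $\chi'_{\ell}>(1+\varepsilon)\Delta$, and others with $\chi'_f=\Delta$ and $\chi'>(1+\varepsilon)\Delta$. For edges of size $r$, both ratios can be $(1-o(1))\ln r$. It follows that the List Square Coloring Conjecture fails by a constant factor for bipartite graphs in which one side has all degrees equal to three, and three cannot be lowered.
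\end{abstract}

\maketitle

\section{Introduction}
We write $\chi(G)$, $\chi_f(G)$ and $\chi_{\ell}(G)$ for the chromatic, fractional chromatic and list-chromatic numbers of a graph $G$, and call $G$ \emph{chromatic-choosable} when $\chi_{\ell}(G)=\chi(G)$. The \emph{square} $G^2$ joins all pairs of vertices at distance one or two in $G$. The \emph{line graph} of a hypergraph $H$ joins the intersecting pairs of edges of $H$, and its three coloring parameters are denoted $\chi'(H)$, $\chi'_f(H)$ and $\chi'_{\ell}(H)$. Our hypergraphs may have repeated edges. If $H$ is $r$-uniform with maximum degree $\Delta(H)$, then
\[ \Delta(H)\leq\chi'_f(H)\leq\chi'(H)\leq\chi'_{\ell}(H)\leq r\Delta(H). \]

Line graphs of multigraphs, total graphs and squares have each been conjectured to be chromatic-choosable. The last of these statements, the List Square Coloring Conjecture (LSCC) of Kostochka and Woodall \cite{KW}, was refuted by Kim and Park \cite{KP}, who later found bipartite counterexamples \cite{KPbip}. Kosar, Petrickova, Reiniger and Yeager \cite{KPRY} showed that $\chi_{\ell}/\chi$ is unbounded on $k$th powers for every $k$, and Noel \cite{N} has now found a total graph that is not chromatic-choosable.

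For line graphs, the asymptotic statement has held up much better. If $H$ is $r$-uniform, $r$ is fixed, and all codegrees are $o(\Delta)$, then $\chi'(H)\sim\Delta$ by a theorem of Pippenger and Spencer \cite{PS}, and $\chi'_{\ell}(H)\sim\Delta$ by a theorem of Kahn \cite{Klist}. For $r=2$, Kahn \cite{Kmulti,Kmultilist} proved $\chi'_{\ell}\sim\chi'\sim\chi'_f$ with no hypothesis on codegrees. He proposed the following common generalization \cite{KICM}; see also the survey \cite{KKKMO}.

\begin{conjecture}[Kahn]\label{conj}
For fixed $r$, every $r$-uniform hypergraph $H$ satisfies $\chi'_{\ell}(H)\sim\chi'(H)\sim\chi'_f(H)$ as $\Delta(H)\to\infty$.
\end{conjecture}

We disprove each half of this conjecture for every $r\geq3$.

\begin{restatemain}
There is a constant $\varepsilon>0$ such that, for arbitrarily large $\Delta$, there are $3$-uniform hypergraphs $H$ of maximum degree $\Delta$ of each of the following kinds:
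\begin{enumerate}
\item[(a)] $\chi'(H)=\Delta$ and $\chi'_{\ell}(H)>(1+\varepsilon)\Delta$;
\item[(b)] $\chi'_f(H)=\Delta$ and $\chi'(H)>(1+\varepsilon)\Delta$.
\end{enumerate}
\end{restatemain}

Adding new vertices of degree one to every edge does not change the line graph. So the theorem also holds for each $r\geq4$, and then without repeated edges.

The theorem locates the point at which the asymptotic form of the LSCC breaks down. If $G$ is bipartite and all degrees on one side are two, then $G^2$ is the total graph of a multigraph $H$. Coloring the vertices of $H$ before its edges gives $\chi_{\ell}(G^2)\leq\chi'_{\ell}(H)+2$, so $\chi_{\ell}(G^2)\sim\chi(G^2)$ by \cite{Kmultilist}. Degree three is different.

\begin{restatesquare}
There is a constant $c>0$ and a family of bipartite graphs $G$, with all degrees on one side equal to three and with $\chi(G^2)$ unbounded, such that $\chi_{\ell}(G^2)\geq(1+c)\chi(G^2)$.
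\end{restatesquare}

In section \ref{sec:large} we show that Conjecture \ref{conj} cannot be repaired by allowing an absolute constant factor.

\begin{restatelarge}
Fix a sufficiently large $r$. For arbitrarily large $\Delta$, there are $r$-uniform hypergraphs $H$ of maximum degree $\Delta$, without repeated edges, of each of the following kinds:
\begin{enumerate}
\item[(a)] $\chi'(H)=\Delta$ and $\chi'_{\ell}(H)>(\ln r-4\ln\ln r)\Delta$;
\item[(b)] $\chi'_f(H)=\Delta$ and $\chi'(H)>(\ln r-4\ln\ln r)\Delta$.
\end{enumerate}
\end{restatelarge}

\begin{question}
Does Conjecture \ref{conj} hold for $3$-uniform hypergraphs without repeated edges?
\end{question}

The examples in \cite{KP,KPRY} contain induced complete multipartite graphs with many large parts, whose list-chromatic numbers were estimated by Alon \cite{A}. The line graph of an $r$-uniform hypergraph has no induced $K_{1,r+1}$, so that route is closed to us. We keep only an approximate form of one property of such graphs: every independent set is confined to a single part. To enforce it we use powers of a complete graph under the categorical product, where large independent sets are essentially determined by one coordinate, as shown by Alon, Dinur, Friedgut and Sudakov \cite{ADFS}. Lemma \ref{lem:mix} is a variant of their result, proved by the same spectral approach. The random partitions that bound the edge size are in the spirit of Hazan, Safra and Schwartz \cite{HSS}, and the rings that reduce it to three come from the classical reduction to $3$-dimensional matching \cite{GJ}.

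\section{Construction}\label{sec:construction}

Let $h$ be a large multiple of $6$, and put
\[ q=h^{10},\qquad d=\ceil{120\,h\ln h}. \]
Two more parameters $n$ and $m$ are chosen after $h$, in this order. The maximum degree will grow with $n$. We always take $m$ large in terms of $h$ and $n$, and divisible enough for all the equal distributions below to be possible. Put $N=mq^{n-1}$.

An \emph{atom} is a pair $(x,y)\in\Z_q^n\times[m]$, and $x$ is its \emph{point}. There are $qN$ atoms. For $i\in[n]$ and $c\in\Z_q$, the \emph{slice} $S_{i,c}$ is the set of atoms $(x,y)$ with $x_i=c$. A slice has $N$ atoms, and two slices share at most $N/q$ atoms.

A \emph{frame} is a sequence $(x^1,\dotsc,x^q)$ of points such that $x^1_i,\dotsc,x^q_i$ is a permutation of $\Z_q$ for every $i$. A \emph{cell system} consists of $d$ partitions of the atoms. Each has $N$ parts of size $q$, called \emph{cells}, and the points of the atoms in any cell form a frame. Cells from different partitions are regarded as distinct. Note that every slice has exactly one atom in every cell.

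A set of atoms is \emph{independent} if it has at most one atom in every cell. The system is \emph{rigid} if for every independent set $I$ there is a slice $S$ with
\[ |I\setminus S|\leq 4N/h. \]
Lemma \ref{lem:rigid} will show that rigid systems exist. What matters is that $d$ does not depend on $n$.

Fix a rigid system, with $n>6$ a multiple of $6$, and let $t\in\{1,6\}$. We build a hypergraph $H_t$ in three steps.

\emph{Ports and test edges.} A \emph{port} is an orbit of atoms under the map $(x,y)\mapsto(x+(3,\dotsc,3),y)$. There are $3N$ ports, each with $q/3$ atoms, and each is a vertex of $H_t$. The points in a port have a common residue $z\in\Z_3^n$. The port contains exactly one atom of $S_{i,c}$ if $z_i\equiv c\pmod 3$, and none otherwise. Every residue belongs to $m'=m(q/3)^{n-1}$ ports, so we name the ports $(z,p)$ with $z\in\Z_3^n$ and $p\in[m']$.

To each $p\in[m']$ assign a partition $\pi_p$ of $[n]$ into $t$-sets, using all such partitions equally often. For $T\subset[n]$, let $e_T$ be the vector that is $0$ on $T$ and $1$ elsewhere. For each $p$ and each $T\in\pi_p$, the triples
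\[ \{(z,p),\ (z+e_T,p),\ (z+2e_T,p)\} \]
partition $\Z_3^n\times\{p\}$. These triples are the \emph{test edges} of \emph{type} $T$. There are $Nn/t$ test edges, and all $t$-subsets of $[n]$ occur equally often as types.

\emph{Layers and rings.} There are two disjoint \emph{layers} of further vertices, numbered $1$ and $2$. Each layer has one vertex for every cell, and a \emph{ring} of vertices $u_0,w_0,\dotsc,u_d,w_d$ for every atom $a$. Let $v_0$ be the port containing $a$. For $j\in[d]$, let $v_j$ be the vertex of this layer for the cell containing $a$ in the $j$th partition. The ring carries the \emph{on-edges} $\{u_j,w_j,v_j\}$ and the \emph{off-edges} $\{w_j,u_{j+1}\}$, for $0\leq j\leq d$, where $u_{d+1}=u_0$. Ports belong to neither layer.

\emph{Multiplicities.} For $i\in[n]$ and $c\in\{0,1,2\}$, let $M_{i,c}$ consist of the following edges:
\begin{itemize}
\item in each layer $s$, the on-edges of the atoms in $S_{i,c+s}$ and the off-edges of all other atoms;
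\item the test edges whose type contains $i$ and whose ports have $z_i=c$.
\end{itemize}
This is a perfect matching. Indeed, every ring vertex and cell vertex is covered once, and a port is covered by a test edge, from layer $1$, or from layer $2$, according as $z_i$ is $c$, $c+1$ or $c+2$ modulo $3$.

If an edge lies in $\mu$ of these $3n$ matchings, put $\floor{\mu/t}$ copies of it in $H_t$. A test edge has $\mu=t$, so it appears once. Finally, add a new vertex of degree one, belonging to neither layer, to each copy of each off-edge. Now $H_t$ is $3$-uniform. We write $D=3n/t$, so there are $ND/3$ test edges.

\section{Proof of Theorem \ref{mainthm}}

We begin with two lemmas that produce rigid systems. For a function on $\Z_q^n$, expectations, inner products and norms refer to the uniform measure. If $f\geq0$ and $\E f=1$, then $\Pr_f$ and $\E_f$ refer to the distribution with density $f$.

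\begin{lemma}\label{lem:mix}
There is an absolute constant $h_0$ such that the following holds for all $h\geq h_0$ and all $n$. Let $f,g$ be densities on $\Z_q^n$ with $f+g\leq qh$, and suppose that
\[ \min\{\Pr\nolimits_f[x_i=c],\ \Pr\nolimits_g[x_i=c]\}\leq 1/h\quad\text{for all $i$ and $c$.} \]
Choose a uniformly random frame. Independently for each of its points $x$, mark $x$ red with probability $f(x)/(qh)$, blue with probability $g(x)/(qh)$, and otherwise not at all. Then both marks appear with probability at least $1/(5h^2)$.
\end{lemma}

\begin{proof}
All asymptotic notation here is as $h\to\infty$, uniformly in $n$.

Write $f=\sum_jf_j$ for the orthogonal decomposition by levels. That is, $f_j$ lies in the span of the products of $j$ mean-zero functions of distinct single coordinates. Suppose that $(x,x')$ is a random pair of uniform points, that the pairs $(x_i,x'_i)$ are independent, and that $\E[\varphi(x_i)\psi(x'_i)]=\theta\langle\varphi,\psi\rangle$ for all mean-zero $\varphi,\psi$ on $\Z_q$. Multiplying over coordinates gives, for any two functions $f$ and $g$,
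\begin{equation}\label{eq:levels}
\E[f(x)g(x')]=\sum_j\theta^j\langle f_j,g_j\rangle.
\end{equation}
Two points at distinct positions of a random frame form such a pair, with $\theta=-1/(q-1)$.

Put $a_{ic}=\Pr_f[x_i=c]-1/q$ and $b_{ic}=\Pr_g[x_i=c]-1/q$. Then $f_1(x)=q\sum_ia_{ix_i}$, so $\langle f_1,g_1\rangle=q\sum_{i,c}a_{ic}b_{ic}$. We need a truncated form of the usual level-one inequality: if $2/q\leq\tau\leq1$, then
\begin{equation}\label{eq:levelone}
\sigma:=\sum_{i,c:\ |a_{ic}|\leq\tau}a_{ic}^2\leq4\tau\ln q.
\end{equation}
To see this, let $Z(x)$ be the sum of those $a_{ix_i}$ that have absolute value at most $\tau$. Then $\E_fZ-\E Z=\sigma$. Jensen's inequality, the bound $f\leq q^2$, and the inequality $e^u\leq1+u+u^2$ for $|u|\leq1$ give
\[ \exp(\E_fZ/\tau)\leq q^2\,\E e^{Z/\tau}\leq q^2\exp\left(\frac{\E Z}{\tau}+\frac{\sigma}{q\tau^2}\right). \]
Hence $\sigma/\tau\leq2\ln q+\sigma/(2\tau)$, which is \eqref{eq:levelone}. The same bound holds for the $b_{ic}$.

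By hypothesis, every pair $(i,c)$ has $|a_{ic}|\leq1/h$ or $|b_{ic}|\leq1/h$. Apply Cauchy--Schwarz to each kind of term, using \eqref{eq:levelone} with $\tau=1/h$ and with $\tau=1$. This yields $\sum|a_{ic}b_{ic}|\leq8h^{-1/2}\ln q=o(1)$. Also $\|f\|_2^2,\|g\|_2^2\leq qh$, so when $|\theta|=1/(q-1)$ the levels $j\geq2$ contribute at most $qh/(q-1)^2=o(1)$ in absolute value to \eqref{eq:levels}. Thus the random frame satisfies
\begin{equation}\label{eq:pairs}
\E[f(x^1)g(x^q)]=1+o(1),\qquad \E[f(x^1)f(x^2)]\leq2.
\end{equation}
For the second bound we used that its level-one term is not positive.

We next pass from pairs of points to the whole frame. Let $R_i=\{x^1_i,\dotsc,x^{q/2}_i\}$, and put $R=\prod_iR_i$ and $\overline R=\prod_i(\Z_q\setminus R_i)$. Given $R$, the two halves of the frame are independent. Each point of the first half is uniform on $R$, and each point of the second is uniform on $\overline R$. Let $F$ and $\overline F$ be the averages of $f$ on $R$ and on $\overline R$, and let $G$ be the average of $g$ on $\overline R$. Then $\E[FG]=1+o(1)$ by \eqref{eq:pairs}.

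Two independent uniform points of $R$ satisfy \eqref{eq:levels} with
\[ \theta=\frac2q-\Bigl(1-\frac2q\Bigr)\frac1{q-1}=\frac1{q-1}. \]
So the average of $\sum_{j\geq2}f_j$ on $R$, or on $\overline R$, has second moment $o(1)$. The averages of $f_1$ on $R$ and on $\overline R$ cancel. Therefore $\E(F+\overline F-2)^2=o(1)$. Since $\overline F\geq0$, the variable $F-\min(F,2)$ has second moment $o(1)$. The same is true for $G$, and so
\begin{equation}\label{eq:trunc}
\E[\min(F,2)\min(G,2)]=1+o(1).
\end{equation}

Let $X$ count the red points in the first half, and put $F^*=2h\Pr[X\geq1\mid R]$. We have $\E[X\mid R]=F/(2h)$, and $\E\binom X2\leq1/(4h^2)$ by \eqref{eq:pairs}. The indicator of $X\geq1$ lies between $X-\binom X2$ and $X$, so $F^*\leq F$ and $\E(F-F^*)\leq1/(2h)$. Define $G^*$ in the same way from the blue points in the second half. Replacing $F,G$ by $F^*,G^*$ lowers the left side of \eqref{eq:trunc} by at most $2/h$. Hence both marks appear with probability at least $\E[F^*G^*]/(4h^2)\geq(1-o(1))/(4h^2)$.
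\end{proof}

\begin{lemma}\label{lem:rigid}
Let $h\geq h_0$ be a multiple of $6$. For every $n$, a rigid cell system exists whenever $m$ is a sufficiently large multiple of $(q!)^n$.
\end{lemma}

\begin{proof}
Take a sequence of $N$ frames in which all $(q!)^n$ frames occur equally often. Each point $x$ occurs $m$ times in it. Match these occurrences to the atoms $(x,y)$ by a uniformly random bijection, independently for each $x$. This partitions the atoms into cells. We use $d$ independent partitions of this kind.

Call a pair $(A,B)$ of disjoint sets of atoms \emph{separated} if $|A|=|B|=N/h$ and no slice contains more than $N/h^2$ atoms of each. We first show that, with positive probability, every separated pair has a cell meeting both of its sets.

Fix a separated pair. Let $\alpha(x)$ and $\beta(x)$ be the proportions of the atoms with point $x$ that lie in $A$ and in $B$. Then $f=qh\alpha$ and $g=qh\beta$ satisfy the hypotheses of Lemma \ref{lem:mix}. Mark each occurrence of each point $x$ independently, red with probability $\alpha(x)$ and blue with probability $\beta(x)$. The probability that none of the $N$ frames has both marks is at most $\exp(-N/(5h^2))$.

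For a given $x$, the numbers of red and blue occurrences take at most $(m+1)^2$ pairs of values, and the mean $(\alpha(x)m,\beta(x)m)$ is a most likely pair. Conditioned on this outcome for every $x$, the marks are distributed as the positions of $A$ and $B$ in one random partition. So the probability that no cell of any partition meets both sets is at most
\[ (m+1)^{2dq^n}\exp\bigl(-dN/(5h^2)\bigr)\leq(m+1)^{2dq^n}\exp\bigl(-24(N/h)\ln h\bigr). \]
The number of separated pairs is at most
\[ \binom{qN}{N/h}^2\leq(eqh)^{2N/h}=\exp\bigl((2+22\ln h)N/h\bigr). \]
As $\ln h>1$, the product of these bounds tends to zero as $m\to\infty$. Fix a system in which every separated pair has a cell meeting both sets.

Suppose that $I$ is independent and that $|I\setminus S|>4N/h$ for every slice $S$. Note that $|I|\leq N$. Call a slice \emph{heavy} if it contains more than $N/h^2$ atoms of $I$. There are fewer than $2h^2$ heavy slices, since $2h^2$ of them would cover more than $2N-2h^4N/q>N$ atoms of $I$. Discard the atoms of $I$ that lie in two or more heavy slices; there are at most $2h^4N/q\leq N/h$ of these. Divide the remaining atoms into groups, with one group for each heavy slice and a singleton group for each atom in no heavy slice.

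Every group lies in a slice, so more than $3N/h$ of the remaining atoms lie outside it. It follows that the groups can be split into two families, each covering at least $N/h$ atoms. Indeed, if some group has at least $N/h$ atoms, let it form the first family. Otherwise, add groups to the first family until it first covers at least $N/h$ atoms, at which time it covers fewer than $2N/h$.

Choose $N/h$ atoms from each family. No heavy slice meets both of the chosen sets, so they are separated. Some cell therefore meets both, contradicting the independence of $I$.
\end{proof}

We now turn to the hypergraphs $H_t$.

\begin{lemma}\label{lem:degrees}
We have $\Delta(H_t)=\chi'_f(H_t)=D$, and if $t=1$ then also $\chi'(H_t)=D$. Every vertex in a layer has degree at least $D-q$.
\end{lemma}

\begin{proof}
Choose one of the $3n$ matchings $M_{i,c}$ uniformly at random. Replace each of its edges by a uniformly random copy, omitting edges that have no copy. Every edge of $H_t$ is chosen with probability at least $t/(3n)$, so $\chi'_f(H_t)\leq D$. When $t=1$, each of the $D$ matchings can be given its own copies, so $\chi'(H_1)\leq D$.

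An atom with point $0$ lies in none of the slices $S_{i,c+s}$ used in these matchings. Its off-edges thus have $D$ copies, and $\Delta(H_t)\geq D$. Finally, before copies are taken, a vertex in a layer lies in at most $q$ edges. Their values of $\mu/t$ sum to $D$, and rounding loses less than one for each.
\end{proof}

\begin{lemma}\label{lem:home}
Let $M$ be a matching in $H_t$ that leaves exactly $\gamma$ vertices of a given layer uncovered. There is an $i\in[n]$ such that at most $4N/h+\gamma$ test edges in $M$ have a type not containing $i$.
\end{lemma}

\begin{proof}
We work in the given layer. The on-edges and off-edges of a ring alternate around a cycle. So if $M$ covers the ring, it uses all the on-edges or all the off-edges. Let $I$ be the set of atoms for which $M$ uses all the on-edges. Since $M$ is a matching, $I$ is independent.

Consider the $N$ cells of the first partition. If such a cell has no atom of $I$, then either its vertex is uncovered, or it contains an atom whose ring has an uncovered vertex. Hence $|I|\geq N-\gamma$. By rigidity, some slice $S=S_{i,c}$ satisfies
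\[ |S\setminus I|=N-|I|+|I\setminus S|\leq\gamma+4N/h. \]

Take a test edge in $M$ whose type does not contain $i$. Its three ports have three different values of $z_i$, so one of them contains an atom $a\in S$. If $a$ were in $I$, this port would also be covered by an on-edge in $M$. Thus $a\in S\setminus I$. Different test edges in $M$ have different ports, and so they give different atoms $a$.
\end{proof}

Our lists are the standard ones for complete multipartite graphs; compare \cite{A}.

\begin{lemma}\label{lem:lists}
Let a set be divided into $K$ classes of equal size. Give its elements lists so that, within each class, all $\ell$-subsets of a palette of $P$ colors occur equally often. Assign every color to one class. If $k$ is an integer with $P/K\leq k\leq P$, then the proportion of elements whose list has no color assigned to their own class is at least $\binom{P-\ell}{k}/\binom Pk$.
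\end{lemma}

\begin{proof}
In a class to which $j$ colors are assigned, the proportion is $\binom{P-j}{\ell}/\binom P\ell$. This is a convex and nonincreasing function of the integer $j\in[0,P]$, and the average value of $j$ is at most $k$. So the overall proportion is at least $\binom{P-k}{\ell}/\binom P\ell=\binom{P-\ell}{k}/\binom Pk$.
\end{proof}

\begin{theorem}\label{mainthm}
There is a constant $\varepsilon>0$ such that, for arbitrarily large $\Delta$, there are $3$-uniform hypergraphs $H$ of maximum degree $\Delta$ of each of the following kinds:
\begin{enumerate}
\item[(a)] $\chi'(H)=\Delta$ and $\chi'_{\ell}(H)>(1+\varepsilon)\Delta$;
\item[(b)] $\chi'_f(H)=\Delta$ and $\chi'(H)>(1+\varepsilon)\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a multiple $h$ of $6$ with $h\geq\max\{h_0,10^5\}$. Put $\varepsilon=1/(10^6dq)$ and $\ell=\floor{(1+\varepsilon)D}$, and let $n$ be large. By Lemma \ref{lem:degrees}, it suffices to show that $\chi'_{\ell}(H_1)>\ell$ and $\chi'(H_6)>\ell$, where $D$ and $\ell$ take the values belonging to each case.

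For (a), take disjoint sets $\Gamma_1,\Gamma_2$ of $\ell$ colors each. Give the list $\Gamma_s$ to all on-edges and off-edges of layer $s$. Among the $N$ test edges of each type $\{i\}$, distribute the $\ell$-subsets of $\Gamma_1\cup\Gamma_2$ equally as lists. For (b), give every edge the list $\Gamma_1$, and let $\Gamma_2$ be empty. In either case, suppose that there is a proper edge-coloring from the lists.

For each color in $\Gamma_s$, apply Lemma \ref{lem:home} to its color class and layer $s$. Call the resulting coordinate the \emph{home} of the color. A test edge is \emph{stray} if its type does not contain the home of its color.

A layer has $(2d+2)qN+dN\leq5dqN$ vertices. By Lemma \ref{lem:degrees}, a vertex of layer $s$ is missed by at most $\ell-D+q\leq\varepsilon D+q$ colors of $\Gamma_s$. Summing Lemma \ref{lem:home} over all colors, we find that the number of stray edges is at most
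\[ 2\ell\cdot\frac{4N}{h}+10dqN(\varepsilon D+q)\leq\left(\frac{17}{10^5}+\frac{10dq^2}{D}\right)ND<\frac{ND}{3000}. \]
So the proportion of test edges that are stray is less than $10^{-3}$.

In case (a) we have $D=3n$, so there are $2\ell\leq7n$ colors and $n$ types. By Lemma \ref{lem:lists}, the proportion of stray test edges is at least $\binom{\ell}{7}/\binom{2\ell}{7}$, which tends to $2^{-7}$ as $n\to\infty$.

In case (b) we have $D=n/2$, so $\ell\leq2n/3$. At least $n/3$ coordinates are then the home of no color, and a test edge whose type consists of such coordinates is stray. The proportion of stray test edges is thus at least $\binom{n/3}{6}/\binom n6$, which tends to $3^{-6}$.

Both limits exceed $10^{-3}$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:square}
There is a constant $c>0$ and a family of bipartite graphs $G$, with all degrees on one side equal to three and with $\chi(G^2)$ unbounded, such that $\chi_{\ell}(G^2)\geq(1+c)\chi(G^2)$.
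\end{corollary}

\begin{proof}
Let $G$ be the incidence graph of $H_1$. In $G^2$, the edges of $H_1$ induce the line graph of $H_1$. Hence $\chi(G^2)\geq D$ and $\chi_{\ell}(G^2)>(1+\varepsilon)D$.

Two vertices of $H_1$ are adjacent in $G^2$ when they lie in a common edge. Give color $1$ to all $u_j$, color $2$ to all $w_j$, and color $3$ to the cell vertices and the added vertices of degree one. Give a port $(z,p)$ color $3$, $4$ or $5$ according to the value of $\sum_iz_i$ in $\Z_3$. Since $n-1$ is not divisible by $3$, the ports of a test edge get distinct colors, and the coloring is proper. Using $D$ further colors on the edges of $H_1$ gives $\chi(G^2)\leq D+5$. So $c=\varepsilon/2$ works for large $D$.
\end{proof}

\section{Larger edges}\label{sec:large}
When edges may be large, rings are unnecessary, because an edge can itself contain all the cells of an atom. Rigidity then restricts every matching, however many vertices it leaves uncovered, and the gap grows.

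\begin{theorem}\label{thm:large}
Fix a sufficiently large $r$. For arbitrarily large $\Delta$, there are $r$-uniform hypergraphs $H$ of maximum degree $\Delta$, without repeated edges, of each of the following kinds:
\begin{enumerate}
\item[(a)] $\chi'(H)=\Delta$ and $\chi'_{\ell}(H)>(\ln r-4\ln\ln r)\Delta$;
\item[(b)] $\chi'_f(H)=\Delta$ and $\chi'(H)>(\ln r-4\ln\ln r)\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $h$ be the largest multiple of $6$ not exceeding $r/(250\ln r)$. Then $h\geq h_0$ and $2d<r$. It suffices to find $2d$-uniform examples, since we may add $r-2d$ new vertices to each edge. Put $\lambda=\ceil{\ln r-4\ln\ln r}$. As $\lambda^2/h=O((\ln r)^3/r)$, for large $r$ we have
\begin{equation}\label{eq:gap}
\left(1-\frac1\lambda\right)^{\lambda^2}\geq e^{-\lambda-1}\geq\frac{(\ln r)^4}{e^2r}>\frac{8\lambda^2}{h}.
\end{equation}

Let $t=1$ for (a) and $t=\lambda^2$ for (b). Let $n$ be a large multiple of $t$, and take a rigid cell system. To each $y\in[m]$ assign a partition $\pi_y$ of $[n]$ into $t$-sets, using all such partitions equally often. The vertices of $H$ are the cells. For each $y$ and each $T\in\pi_y$, divide the atoms with second entry $y$ into the pairs
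\[ \{(x,y),\ (x+\tfrac q2e_T,y)\}. \]
Each pair gives one edge of $H$, consisting of all cells that contain one of its two atoms. The two points agree on $T$, so no cell contains both atoms. Thus $H$ is $2d$-uniform and regular of degree $\Delta=qn/t$, and it has $N\Delta/2$ edges.

Say that an edge \emph{belongs} to a slice if both its atoms do. The edge displayed above belongs to exactly $t$ slices, namely the $S_{i,x_i}$ with $i\in T$. The edges belonging to a given slice pair up its atoms, so they form a perfect matching. Giving each of these $qn$ matchings weight $1/t$ shows that $\chi'_f(H)=\Delta$. If $t=1$, it shows that $\chi'(H)=\Delta$.

The atoms of the edges in any matching are distinct and form an independent set. By rigidity, all but at most $4N/h$ edges of the matching belong to a single slice. Given a proper edge-coloring, choose such a slice as the \emph{home} of each color, and call an edge \emph{stray} if it does not belong to the home of its color. If there are at most $\lambda^2\Delta$ colors, the proportion of stray edges is at most
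\begin{equation}\label{eq:stray}
\frac{\lambda^2\Delta\cdot4N/h}{N\Delta/2}=\frac{8\lambda^2}{h}.
\end{equation}

For (a), the slices divide the edges into $\Delta$ classes of equal size. Assign lists as in Lemma \ref{lem:lists}, with $P=\lambda^2\Delta$, $\ell=\lambda\Delta$ and $k=\lambda^2$. In a proper coloring from these lists, the proportion of stray edges would be at least $\binom{P-\ell}{k}/\binom Pk$, which tends to $(1-1/\lambda)^{\lambda^2}$ as $n\to\infty$. This contradicts \eqref{eq:gap} and \eqref{eq:stray}. Hence $\chi'_{\ell}(H)>\lambda\Delta$.

For (b), suppose that $H$ has a proper coloring with $\lambda\Delta=qn/\lambda$ colors. At most a $1/\lambda$ fraction of the slices are homes. The $t$ slices to which a uniformly random edge belongs are distributed as $t$ independent uniform slices, conditioned to have distinct coordinates. This condition fails with probability at most $t^2/n$. So the proportion of stray edges is at least $(1-1/\lambda)^{t}-t^2/n$. For large $n$ this again contradicts \eqref{eq:gap} and \eqref{eq:stray}. Hence $\chi'(H)>\lambda\Delta$.
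\end{proof}

\section{Remarks}
The factor $\ln r$ in Theorem \ref{thm:large} is the one lost by rounding a fractional coloring at random. Sample $\ceil{\chi'_f\ln r}$ matchings independently from an optimal fractional edge-coloring. Each edge stays uncovered with probability at most $1/r$. If $r$ is fixed and $H$ has $e^{o(\Delta)}$ vertices, the bounded differences inequality shows that with high probability the uncovered edges have maximum degree at most $(1/r+o(1))\Delta$. Coloring them greedily gives $\chi'(H)\leq(\ln r+1+o(1))\chi'_f(H)$. Our examples have more vertices than this argument allows, so it does not prove that Theorem \ref{thm:large} is sharp.

The constant $\varepsilon$ in Theorem \ref{mainthm} is extremely small. We have not tried to optimize it, and we do not know the largest limiting values of $\chi'_{\ell}/\chi'$ and $\chi'/\chi'_f$ for $3$-uniform hypergraphs.

\end{document}
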